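# Gaussian fluctuations for minimal matchings and optimal hard-core packings in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the length of the minimal Euclidean matching of $n$ uniform points in $[0,1]^d$ satisfies a central limit theorem for every $d\ge3$, with variance asymptotic to a positive multiple of $n^{1-2/d}$. With Su's recent planar theorem, this settles the problem in all dimensions $d\ge2$. We prove the same result, for all $d\ge 2$, for the largest total radius of non-overlapping balls centred at the points. Both theorems also hold for Poisson input.

## 1. Introduction

A *hard-core system* on a finite set $X\subset\mathbb R^d$ is a choice of radii $\rho_x\ge0$ with $\rho_x+\rho_y\le|x-y|$ for $x\ne y$. The lilypond model is the greedy hard-core system: it maximizes the increasingly ordered list of radii lexicographically. Last and Penrose [LP] proved central limit theorems for it, including one for the sum of its radii.

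Their proof, like most such proofs in stochastic geometry, rests on stabilization [KL, PY]. A change in the input travels only along descending chains, and these are short. This mechanism is lost when one optimizes a sum. We treat two such problems.

* $M(X)$ is the least total length of a matching of $X$ with $\lfloor |X|/2\rfloor$ edges.
* $K(X)$ is the largest value of $\sum_x\rho_x$ over all hard-core systems, with $K(X)=0$ if $|X|\le1$.

The two are close relatives. For even $|X|$, linear programming duality expresses $M(X)$ as the largest total width of a non-overlapping system of balls around points and moats around odd sets [JP].

Let $U_n$ consist of $n$ independent uniform points in $[0,1]^d$, and let $P_n$ be a Poisson process of intensity $n$ on $[0,1]^d$.

**Theorem 1.** *Let $d\ge3$. There are constants $0<\tau^2\le\sigma^2<\infty$, depending only on $d$, such that*
$$\frac{\operatorname{Var}M(U_n)}{n^{1-2/d}}\to\tau^2,\qquad \frac{M(U_n)-\mathbb EM(U_n)}{n^{1/2-1/d}}\Rightarrow\mathcal N(0,\tau^2).$$
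*The same holds for $P_n$, with $\sigma^2$ in place of $\tau^2$.*

**Theorem 2.** *For every $d\ge2$ the same conclusions hold for $K$, with different constants.*

### Previous results

The law of large numbers for $M$ is classical [Y]. Its Gaussian limit was listed as an open problem by Chatterjee [C1, Section 5].

* Rhee [R] and Talagrand [T1] bounded the variance by $n^{1-2/d}$ up to logarithmic factors. Feng [F] recently removed the logarithms.
* Chatterjee [C2] proved fluctuation lower bounds for a class of sampling laws that excludes the uniform law.
* Su [S] recently proved the central limit theorem for $d=2$, and also treated the planar travelling salesman problem.
* Krishnan and Ray [KR] proved a central limit theorem in all dimensions for the ground state of the lattice monomer–dimer model with independent weights. There any vertex may stay unmatched at a local cost.

Su's method follows Aizenman and Wehr [AW]. It uses the planar coincidence that the boundary error $R^{d-1}$ of a box of side $R$ has the same order as its fluctuations $R^{d/2}$. For $d\ge3$ the boundary error is much larger.

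To my knowledge, the Gaussian limit, the convergence of the variance and the positivity of $\tau^2$ in Theorem 1 are all new. So is Theorem 2, although its planar case may also be accessible by Su's criterion. We obtain no rate of convergence, and the travelling salesman problem for $d\ge3$ is not covered.

### Method

We show that the points outside a large block affect the fluctuations produced inside it by only $o(R^{d/2})$. The optimal matchings with and without the outside points differ along alternating paths. The proof has two main steps.

1. A typical sub-box of side $r$ meets at most eleven of these paths, however large the fixed number $r$ is (Section 3).
2. One matching can therefore be made to imitate the other in that sub-box at cost $O(r)$. The two optimal values then share an approximate supergradient. Since $r\ll r^{d/2}$ when $d\ge3$, an optimal transport argument shows that they fluctuate together (Section 4).

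Comparing two ground states through their disagreement set, and perturbing the input locally along that set, are ideas from Newman–Stein [NS] and [KR]. The comparison of $r$ with $r^{d/2}$ is of Imry–Ma type, as in [AW]. Conditioning on cell parities (Section 5) also appears in [F, S].

## 2. Preliminaries

Point sets are finite labelled families, and $X+A$ denotes their union. The length of a multigraph $\Gamma$ is $\ell(\Gamma)$. Constants $C,c>0$ depend only on $d$ and on any subscripts. A *cell* is a unit cube of the integer grid. For an integer $r$, an *$r$-box* is a cube of the grid of side $r$. Throughout, $d\ge2$.

### 2.1 Deterministic facts

The triangle inequality gives the following two facts. For the second, decompose $\Gamma$ into cycles and paths that pair up its odd vertices.

**(M1)** Moving one point a distance $t$ changes $M$ by at most $t$. Adding two points $u,v$ changes it by at most $|u-v|$. Adding one point $z$ to $X$ changes it by at most $\operatorname{diam}(X+z)$.

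**(M2)** If $\Gamma$ is a multigraph on $X$ in which at most one vertex has even degree, then $\ell(\Gamma)\ge M(X)$.

A *cycle cover* is a loopless multigraph with all degrees equal to $2$. Suppose $|X|\ge2$.

**(K1)** The least length of a cycle cover of $X$ is $2K(X)$ (Eppstein [Ep]). In particular, $K$ is $1$-Lipschitz in each point. Summing the hard-core constraints shows that every loopless multigraph on $X$ with all degrees at least $2$ has length at least $2K(X)$.

**(K2)** $|K(X+z)-K(X)|$ is at most the distance from $z$ to the second nearest point of $X$.

To prove (K2), note first that $\rho_z$ is at most the distance from $z$ to $X$. Conversely, take an optimal system on $X$ and give $z$ radius $0$. At most one ball, centred at $y$ say, has $z$ in its interior. It must shrink by $\rho_y-|z-y|$, which is at most $|z-y'|$ for every $y'\in X$ other than $y$.

An *optimizer* means an optimal matching or an optimal cycle cover. Ties are broken by a fixed order on labelled graphs. This has the following consequence.

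**(T)** If one point $v$ moves and all others stay fixed, the chosen optimizer is determined by the list of neighbours of $v$.

Indeed, the length differences between graphs with the same list do not depend on the position of $v$.

**Lemma 3.** *Let $Q$ be a cube of side $R$ and let $1\le t\le R$. In any optimizer, at most $C(R/t)^d$ points of $Q$ have an edge longer than $t$.*

*Proof.* Partition $Q$ into $C(R/t)^d$ sets of diameter at most $t/2$. Partition the directions into $C$ sets of angular diameter at most $\pi/3$. Classify the long edges $ua$ with $u\in Q$ by the position of $u$ and the direction of $a-u$.

Among any four edges in one class there are two, $ua$ and $vb$, with $u\ne v$ and $a\ne b$. For these,
$$|u-v|+|a-b|\le2|u-v|+\max(|a-u|,|b-v|)<|a-u|+|b-v|.$$
Replacing them by $uv$ and $ab$ contradicts optimality. ∎

For a finitely supported complex sequence $(z_k)_{k\in\mathbb Z}$ and $0<p\le1/2$, define the one-sided averages
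$$Z_p^\pm(k)=\sum_{m\ge1}p(1-p)^{m-1}z_{k\pm m}.\tag{1}$$

**Lemma 4.** $\displaystyle\sum_{j\ge1}\sum_k|Z^+_{2^{-j}}(k)-Z^-_{2^{-j}}(k)|^2\le C\sum_k|z_k|^2.$

*Proof.* Put $s=|\sin(\xi/2)|$. At frequency $\xi$, the Fourier multiplier of $Z_p^+-Z_p^-$ has modulus
$$\frac{2p|\sin\xi|}{p^2+4(1-p)s^2}\le4\min(s/p,\,p/s).$$
The squares have bounded sum over $p=2^{-j}$. Apply Plancherel's theorem. ∎

### 2.2 A block and its exterior

Let $Q=[0,R)^d$, and let $X$ be a Poisson process on $Q$ of intensity $\lambda\in[1,\Lambda]$. Write $N$ for its vector of cell counts. Given $N$, the labelled points are independent and uniform in their cells.

An *exterior* is a finite set $A=A(N)$ outside $Q$, which may depend arbitrarily on $N$. We let $R\to\infty$ along the factorials, so that any fixed $r$ eventually divides $R$. All such limits are uniform in $\lambda\in[1,\Lambda]$ and in the exterior.

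Let $\alpha$ be the optimizer for $X+A$, and $\beta$ the optimizer for $X$. Given $t\ge1$, call $v\in X$ *irregular* if any of the following holds:

* $v$ is within distance $t$ of $\partial Q$;
* $v$ has an edge longer than $t$ in $\alpha$ or $\beta$;
* $v$ is unmatched in $\alpha$ or $\beta$.

All neighbours of a regular point lie in $X$. By Lemma 3, the number $I_t$ of irregular points satisfies
$$\mathbb EI_t\le C(R/t)^d+C\Lambda tR^{d-1}\qquad(1\le t\le R).\tag{2}$$

For a trail $\gamma$ that alternates between $\alpha$-edges and $\beta$-edges, let $S(\gamma)$ be the length of its $\beta$-edges minus the length of its $\alpha$-edges. *Switching $\gamma$ in $\alpha$* means deleting its $\alpha$-edges and inserting its $\beta$-edges. This changes the length by $S(\gamma)$, and changes degrees only at the two ends. Switching in $\beta$ is the reverse operation and changes the length by $-S(\gamma)$.

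Moving one point $x$ on such a trail changes $S$ through a function
$$\varphi(x)=\sum_{i=1}^k\bigl(|x-b_i|-|x-a_i|\bigr),\qquad k\in\{1,2\},\quad a_i\ne b_j\text{ for all }i,j.\tag{3}$$
This function is real analytic on the connected complement of a finite set. It is not constant, since it is not differentiable at $a_1$. Hence its level sets are Lebesgue null.

We need a uniform version of this fact. Fix $t$ and $D>0$. For $v\in X$, let $n_v$ be the number of other points of $X$ within distance $t$ of the cell of $v$. Put
$$\omega_v(\eta)=n_v^4\,\sup_{\varphi,B}\operatorname{Leb}\{x\in\text{cell of }v:\ e^{i\varphi(x)/D}\in B\}.$$
Here $\varphi$ ranges over the finitely many functions (3) built from those $n_v$ points, and $B$ ranges over discs of radius $\eta$ in $\mathbb C$. Since level sets are null, $\omega_v(\eta)\to0$ as $\eta\to0$. Also, $\omega_v$ increases when points are added. The Mecke formula and dominated convergence therefore give
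$$\mathbb E\sum_{v\in X}\omega_v(\eta)\le\omega(\eta)R^d,\qquad\lim_{\eta\to0}\omega(\eta)=0,\tag{4}$$
where the function $\omega$ depends only on $d,t,D,\Lambda$.

## 3. Few disagreement paths meet a box

In this section $\alpha$ and $\beta$ are matchings. The components of $\alpha\triangle\beta$ are alternating paths and cycles. A cycle lies in $X$ and can be switched in both matchings, so it has $S=0$. Since (3) has null level sets, almost surely there are no cycles.

Let $\nu$ be the number of paths that contain a point of $X$. Each of them contains an unmatched point of $X$ or a point of $X$ matched to $A$. Thus $\nu\le I_t$ for every $t$. Taking $t=\sqrt R$ in (2) gives $\mathbb E\nu=o(R^d)$.

Call an $r$-box in $Q$ *crowded* if it contains vertices of at least $12$ different paths.

**Proposition 5.** *For fixed $r$, the number $\kappa$ of crowded $r$-boxes satisfies $\mathbb E\kappa=o(R^d)$.*

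*Proof.* In each crowded box, mark $12$ vertices on different paths. Orient each path. Make these choices by a rule that depends only on $N$ and the labelled graphs $\alpha,\beta$. Let $V$ be the set of marks, so that $|V|=12\kappa$, and put $D=\sqrt d\,r$.

The *height* $h(v)$ of a mark is the value of $S$ on the part of its path before $v$. Set $z(v)=e^{ih(v)/D}$. On each path, list these values in order, extend the list by zeros, and define $Z_p^\pm(v)$ by (1).

**Step 1: optimality keeps the averages large.** We claim that for every $p$,
$$\sum_{v\in V}|Z_p^+(v)|\ge3\kappa-\frac{\nu}{2p}.\tag{5}$$

Keep each crowded box, together with its marks, independently with probability $p$. Let $\kappa'$ be the number of boxes kept. Consecutive kept marks on the paths bound at least $12\kappa'-\nu$ edge-disjoint segments, all of which lie in $X$. Regard these segments as the edges of a multigraph on the kept boxes. It has no loops, since the marks in a box are on different paths.

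The segments with $S<-D$ form a forest in this multigraph. Suppose instead that $j\ge2$ of them form a cycle. Switch them all in $\alpha$. In each of the $j$ boxes on the cycle, join the two segment ends by an edge if they are distinct. This restores all degree parities and adds length at most $jD$. The result is shorter than $\alpha$, contradicting (M2).

Switching in $\beta$ shows in the same way that the segments with $S>D$ form a forest. So at most $2\kappa'$ segments have $|S|>D$. Since $\cos1\ge1/2$,
$$\sum_{\text{segments}}\cos(S/D)\ge\tfrac12(12\kappa'-\nu)-\tfrac32\cdot2\kappa'=3\kappa'-\nu/2.$$
Marks on one path lie in different boxes, so they are kept independently. The left side therefore has mean $p\sum_v\operatorname{Re}\bigl(\overline{z(v)}Z_p^+(v)\bigr)$. As $\kappa'$ has mean $p\kappa$, this proves (5).

Since $|Z_p^+|\le1$, it follows that
$$\#\{v\in V:|Z_p^+(v)|\ge1/8\}\ge\tfrac32\kappa-\frac\nu{2p}.\tag{6}$$

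**Step 2: large averages on the two sides rarely agree.** Call a mark *flat* at $p$ if $|Z_p^+(v)|\ge1/8$ and $|Z_p^+(v)-Z_p^-(v)|\le\eta$.

Fix $N$, a label $v$, and the positions of all other points. The position $x$ of $v$ is uniform in its cell. Consider the set of $x$ for which $v$ is a regular mark with a given $\alpha$-partner $a$ and $\beta$-partner $b$. By (T), the matchings are constant on this set, and hence so are the orientations and marks.

On this set the heights before $v$ are constant. The heights after $v$ are constants plus $\varphi(x)=|x-b|-|x-a|$. Thus $Z_p^-(v)$ is constant, and $Z_p^+(v)$ is a constant multiple of $e^{i\varphi(x)/D}$. Flatness confines $e^{i\varphi(x)/D}$ to a fixed disc of radius $8\eta$.

Summing over $(a,b)$, the conditional probability that $v$ is a regular flat mark is at most $\omega_v(8\eta)$. By (4), for every $p$,
$$\mathbb E\,\#\{\text{marks flat at }p\}\le\mathbb EI_t+\omega(8\eta)R^d.$$

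**Step 3: averaging over scales.** Each mark counted in (6) is flat or has $|Z_p^+-Z_p^-|>\eta$. Average over $p=2^{-1},\dots,2^{-J}$ and apply Lemma 4 on each path. This gives
$$\tfrac32\mathbb E\kappa\le2^J\mathbb E\nu+\mathbb EI_t+\omega(8\eta)R^d+\frac{CR^d}{\eta^2J}.$$
Divide by $R^d$. Then let $R\to\infty$, $J\to\infty$, $\eta\to0$ and $t\to\infty$, in that order. ∎

## 4. Fluctuations do not feel the exterior

The next lemma says that two functions with a common approximate supergradient have almost the same fluctuations. Its constants do not depend on the dimension $m$.

**Lemma 6.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $f,g$ be $B$-Lipschitz functions on $[0,1]^m$, with the Euclidean norm and Lebesgue measure. Suppose that for every $x$ outside a set of measure at most $\delta$ there is a vector $w(x)$, with $|w(x)|\le B$, such that*
$$\max\{f(y)-f(x),\,g(y)-g(x)\}\le\langle w(x),y-x\rangle+\delta B(1+|y-x|^2)\quad\text{for all }y.\tag{7}$$
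*Then $\operatorname{Var}(f-g)\le\varepsilon B^2$.*

*Proof.* We may take $B=1$. Lebesgue measure $\mu$ on the cube is the image of standard Gaussian measure under a $1$-Lipschitz map. We use three standard facts, the first two inherited from Gaussian measure.

* A $2$-Lipschitz function has fourth moment about its median bounded by an absolute constant.
* For the quadratic Wasserstein distance, $W_2(\mu(\cdot\mid E),\mu)^2\le2\log(1/\mu(E))$ (Talagrand [T2]).
* If $(x,y)$ is the $W_2$-optimal coupling of two laws with densities at most $\rho$, then $(1-s)x+sy$ has density at most $\rho$ for $0\le s\le1$ (McCann [Mc]).

Let $H=f-g$ and $0<\theta<1/4$. Let $h_-$ and $h_+$ be the $\theta$- and $(1-\theta)$-quantiles of $H$. The first fact and Cauchy–Schwarz give
$$\operatorname{Var}H\le(h_+-h_-)^2+C\sqrt\theta.\tag{8}$$

Let $(x,y)$ be the optimal coupling of $\mu(\cdot\mid H\le h_-)$ and $\mu(\cdot\mid H\ge h_+)$. Then $\mathbb E|y-x|^2\le8\log(1/\theta)$. So with probability at least $1/2$ we have $|y-x|\le b:=4\sqrt{\log(1/\theta)}$.

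Put $x_i=x+(i/k)(y-x)$ for $0\le i\le k$. Each $x_i$ has density at most $1/\theta$. If $(k+1)\delta/\theta<1/2$, there is therefore a realization with $|y-x|\le b$ for which (7) holds at every $x_i$. For this realization,
$$f(x_{i+1})-f(x_i)\le\tfrac1k\langle w(x_i),y-x\rangle+\delta(1+b^2),$$
$$g(x_i)-g(x_{i+1})\le-\tfrac1k\langle w(x_{i+1}),y-x\rangle+\delta(1+b^2).$$
When we sum these inequalities over $0\le i<k$, the inner products telescope. Hence
$$h_+-h_-\le H(y)-H(x)\le\frac{2b}k+2k\delta(1+b^2).$$
Choose $\theta$ small, then $k$ large, then $\delta$ small, and apply (8). ∎

Return to the setting of Section 2.2 and define
$$\mathcal V_R(N)=\sup_A\operatorname{Var}\bigl(M(X+A)-M(X)\mid N\bigr).$$

**Proposition 7.** *If $d\ge3$, then $\mathbb E\mathcal V_R(N)=o(R^d)$.*

*Proof.* The supremum is finite by (M1). Choose an exterior $A(N)$ that attains at least half of it, and put $H=M(X+A)-M(X)$.

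Call an $r$-box $q$ *good* if all of the following hold:

* $q$ is not crowded;
* $\alpha\triangle\beta$ has no cycles;
* at most $r^2$ pairs of points of $X$ are closer than $1/r$ and have a member in $q$.

The expected number of such close pairs is at most $C\Lambda^2$. So by Proposition 5, the average $\bar p$ over $q$ of the probability that $q$ is not good satisfies
$$\limsup_{R\to\infty}\bar p\le C\Lambda^2/r^2.\tag{9}$$

Condition on $N$ and on the points outside $q$. The positions of the $n_q$ points in $q$ form a vector $x$, which is uniform on a translate of $[0,1]^{dn_q}$. Let $f(x)=M(X+A)$ and $g(x)=M(X)$. By (M1), both are $B_q$-Lipschitz, where $B_q=(n_q+r^d)^{1/2}$.

Suppose $q$ is good at $x$, and freeze the graphs $\alpha,\beta$ obtained there. Write $\ell_y$ for lengths when the points of $q$ are moved to $y$. Let $w$ be the gradient of $y\mapsto\ell_y(\beta)$ at $x$. Each point contributes a unit vector or zero, so $|w|\le B_q$.

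For vectors $e\ne0$ and $\Delta$ in $\mathbb R^d$,
$$|e+\Delta|-|e|-\frac{\langle e,\Delta\rangle}{|e|}\le\min\Bigl(\frac{|\Delta|^2}{2|e|},2|\Delta|\Bigr)\le r|\Delta|^2+\frac{\mathbf 1\{|e|<1/r\}}r.$$
Summing over the $\beta$-edges with an endpoint in $q$ gives
$$g(y)-g(x)\le\ell_y(\beta)-\ell_x(\beta)\le\langle w,y-x\rangle+2r|y-x|^2+r.\tag{10}$$

We now show that the same vector $w$ works for $f$. At most $11$ paths have vertices in $q$. On the $i$th, let $\gamma_i$ run from its first vertex $u_i$ in $q$ to its last vertex $v_i$ in $q$. Switching $\gamma_i$ in $\beta$ and adding the edge $u_iv_i$ preserves degree parities. So (M2) gives $S(\gamma_i)\le|u_i-v_i|\le\sqrt d\,r$.

Let $\Gamma$ be obtained from $\alpha$ by switching every $\gamma_i$ and adding every edge $u_iv_i$ with $u_i\ne v_i$. Then $\ell_x(\Gamma)\le f(x)+Cr$. By (M2), $f(y)\le\ell_y(\Gamma)$ for all $y$.

Among edges with an endpoint in $q$, the graphs $\Gamma$ and $\beta$ differ in at most three edges per path: the edge before $u_i$, the edge after $v_i$, and $u_iv_i$. Each of these changes length by at most $2|y-x|$. Together with (10), this gives
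$$f(y)-f(x)\le\langle w,y-x\rangle+Cr(1+|y-x|^2).$$

Given $\varepsilon$, take $\delta$ from Lemma 6. Since $d\ge3$, for large $r$ we have $Cr\le\delta r^{d/2}\le\delta B_q$. Thus (7) holds wherever $q$ is good.

The conditional variance of $H$ is therefore at most $\varepsilon B_q^2$ whenever the conditional probability that $q$ is not good is at most $\delta$. In all cases it is at most $CB_q^2$, by the Poincaré inequality on the cube. Apply the Efron–Stein inequality over the $r$-boxes, followed by the Markov and Cauchy–Schwarz inequalities:
$$\mathbb E\operatorname{Var}(H\mid N)\le C_\Lambda R^d\bigl(\varepsilon+\sqrt{\bar p/\delta}\bigr).$$
Use (9), and let $R\to\infty$, then $r\to\infty$, then $\varepsilon\to0$. ∎

## 5. The cutting error for matchings

Fix $\lambda_0\ge1$ and $R$, and put
$$L=R\bigl\lfloor(n/\lambda_0)^{1/d}/R\bigr\rfloor,\qquad\lambda=n/L^d,\qquad s_n^2=L^2n^{1-2/d}=\lambda^{1-2/d}L^d.$$
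Then $\lambda\to\lambda_0$. We take $n$ large enough that $L\ge2R$ and $\lambda_0\le\lambda\le\Lambda:=2\lambda_0$.

Let $Y$ be the rescaled sample $LP_n$ or $LU_n$. Divide $[0,L)^d$ into *blocks* $Q$ of side $R$. For $F=M$ or $F=K$, the *cutting error* is
$$G=G(Y)=F(Y)-\sum_QF(Y\cap Q).$$

**Proposition 8.** *Let $F=M$ and $d\ge3$, or let $F=K$ and $d\ge2$. For every $\varepsilon>0$ there are $\lambda_0$ and $R$ such that $\limsup_n s_n^{-2}\operatorname{Var}G\le\varepsilon$ for both samples.*

In this section we prove the case $F=M$. We show that for every $\lambda_0$ there is $R$ such that
$$\operatorname{Var}G\le CL^d,\tag{11}$$
with $C$ depending only on $d$. This suffices, since $L^d/s_n^2\le\lambda_0^{2/d-1}$, which tends to $0$ as $\lambda_0\to\infty$.

Start with Poisson input. Let $N=(N_i)$ be the cell counts and $\pi$ their parities. Define
$$\psi(N)=\mathbb E[G\mid N],\qquad\chi(\pi)=\mathbb E[G\mid\pi].$$
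We estimate $G-\psi$, $\psi-\chi$ and $\chi$ in turn. Below, $o_R(1)$ tends to zero as $R\to\infty$ for fixed $\lambda_0$, uniformly in $n$.

### 5.1 Positions

The Efron–Stein inequality over blocks gives
$$\operatorname{Var}(G\mid N)\le\sum_Q\mathcal V_R(N|_Q).\tag{12}$$
By Proposition 7, $\mathbb E(G-\psi)^2=o_R(1)L^d$.

### 5.2 Counts, given parities

Let $\xi$ be a Poisson($\lambda$) variable conditioned on having parity $a\in\{0,1\}$. For $k$ of this parity, $\mathbb P(\xi=k+j)\le\mathbb P(\xi=k)\lambda^j/j!$. Hence $\mathbb E[\xi;\xi\ge k]\le C_\Lambda k\,\mathbb P(\xi=k)$ for $k\ge2$. Telescoping $f(\xi)-f(a)$ and using Cauchy–Schwarz gives
$$\operatorname{Var}f(\xi)\le C_\Lambda\mathbb E\bigl[\xi\,(f(\xi)-f(\xi-2))^2;\ \xi\ge2\bigr].$$
The counts are independent given $\pi$, so this tensorizes to
$$\mathbb E(\psi-\chi)^2\le C_\Lambda\,\mathbb E\sum_{i:N_i\ge2}N_i\bigl(\psi(N)-\psi(N-2e_i)\bigr)^2.\tag{13}$$

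Fix $0<\eta<1$ and condition on $N$. For $N_i\ge2$, let $W_i$ be the number of pairs in cell $i$ at distance at most $\eta$, divided by its conditional mean. The $W_i$ are independent, and the variance bound for U-statistics gives $\operatorname{Var}(W_i\mid N)\le C_\eta/N_i$. By Bessel's inequality,
$$\sum_iN_i\operatorname{Cov}(G,W_i\mid N)^2\le C_\eta\operatorname{Var}(G\mid N).$$

By symmetry, $\mathbb E[GW_i\mid N]$ is the conditional mean of $G$ given also that the first two points of cell $i$ are within distance $\eta$. Deleting these two points changes $G$ by at most $2\eta$, by (M1). Therefore
$$|\psi(N)-\psi(N-2e_i)|\le2\eta+|\operatorname{Cov}(G,W_i\mid N)|.$$
So (13) is at most $C_\Lambda\eta^2L^d+C_{\Lambda,\eta}\mathbb E(G-\psi)^2$. Since $\eta$ is arbitrary,
$$\mathbb E(\psi-\chi)^2=o_R(1)L^d.\tag{14}$$

### 5.3 Parities

We show that, with $C$ independent of $\lambda\ge1$,
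$$\operatorname{Var}\mathbb E[M(Y)\mid\pi]\le CL^d.\tag{15}$$

Let $\xi_0$ and $\xi_1$ be Poisson($\lambda$) variables conditioned to be even and odd respectively. Both parities have probability at least $1/3$. The law of $\xi_0+1$ has density $k\mapsto(k/\lambda)\tanh\lambda$ with respect to the law of $\xi_1$. Testing against $1$-Lipschitz functions that vanish at $\lambda$ gives
$$W_1(\xi_0+1,\xi_1)\le\mathbb E\Bigl[|\xi_1-\lambda|\Bigl(\frac{|\xi_1-\lambda|}\lambda+1-\tanh\lambda\Bigr)\Bigr]\le C.$$
Thus the parity of a cell can be changed by adding or deleting an odd number of points, and this number has bounded mean.

Number the cells $1,\dots,L^d$ so that consecutive cells are adjacent. Flipping $\pi_i$ and $\pi_j$ changes $\mathbb E[M(Y)\mid\pi]$ by at most $C|i-j|$, as one sees by pairing up the additions and deletions and using (M1). Flipping $\pi_i$ alone changes it by at most $CL$.

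Now reveal the parities in order. To compare $\pi_i=0$ with $\pi_i=1$, sample the later parities independently in two copies until they first differ, and identically afterwards. At each step they differ with probability at least $1/3$. So the $i$th martingale difference is bounded by $C+CL(2/3)^{L^d-i}$. Summing squares proves (15).

The same bound applies to each block, with $R$ in place of $L$, and the blocks are independent. Hence $\operatorname{Var}\chi\le CL^d$. Together with Sections 5.1 and 5.2, this proves (11) for Poisson input.

### 5.4 Fixed sample size

The sample $LU_n$ is the Poisson sample conditioned on $|Y|=n$, an event of probability at least $c/\sqrt n$. Write $\mathbb E_n$ for this conditional expectation. We keep the functions $\psi$ and $\chi$ defined above.

Since $L\ge2R$, the conditional law of the counts in one block has density at most $C$ with respect to their Poisson law. Thus (12) gives $\mathbb E_n(G-\psi)^2=o_R(1)L^d$.

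Given $\pi$, the variables $(N_i-\pi_i)/2$ are independent and log-concave, with variances at least $c\lambda$. Their sum has a log-concave law $p$ with variance at least $cn$, and so $\max p\le C/\sqrt n$. Hence the law of $\pi$ given $|Y|=n$ also has density at most $C$ with respect to its Poisson law. It follows that
$$\mathbb E_n(\chi-\mathbb E\chi)^2\le CL^d.$$

It remains to treat $\zeta=\psi-\chi$. Let $w=\lceil L^{d/2}\rceil$, so that $w\le2\sqrt n$. For every $k_0$,
$$\sum_{|k-k_0|\le w}p(k)\ge c\,w\,p(k_0).\tag{16}$$
If $p(k_0\pm w)\ge p(k_0)/2$ for one of the two signs, this is immediate from log-concavity. Otherwise $p$ at least halves over every $w$ steps away from $k_0$. The window then has mass at least $1/2$, and (16) follows from $\max p\le C/\sqrt n$.

By (M1), $|\zeta(N+2e_i)-\zeta(N)|\le2\sqrt d$. Efron's theorem [Ef] states that a vector of independent log-concave integer variables, conditioned on its sum, is stochastically increasing in that sum. Given $\pi$, the counts conditioned on $|Y|=n$ and on $|Y|=k$ can therefore be coupled to differ by exactly $|k-n|/2$ added pairs. Averaging over $|k-n|\le2w$ gives
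$$\mathbb E_n[\zeta^2\mid\pi]\le Cw^2+\frac{2\,\mathbb E[\zeta^2\mid\pi]}{\mathbb P\bigl(\bigl||Y|-n\bigr|\le2w\mid\pi\bigr)}.$$
Multiply by $\mathbb P(\pi)\,\mathbb P(|Y|=n\mid\pi)/\mathbb P(|Y|=n)$ and sum over $\pi$. By (16) and (14),
$$\mathbb E_n\zeta^2\le Cw^2+C\frac{\sqrt n}w\,\mathbb E\zeta^2\le CL^d+C\sqrt\Lambda\,o_R(1)L^d.$$
The three estimates give (11) for $LU_n$. This proves Proposition 8 for $M$. ∎

## 6. The cutting error for packings

A defect in a cycle cover can be repaired locally. The argument of Section 3 then gives a stronger conclusion, and Lemma 6 is not needed.

Take $\lambda_0=1$ and $\Lambda=2$. Use the setting of Section 2.2, with $\alpha,\beta$ optimal cycle covers. The event $|X|\le1$ has probability tending to zero and can be ignored in the next two lemmas. Say that $v\in X$ *disagrees* if its multisets of neighbours in $\alpha$ and $\beta$ differ.

**Lemma 9.** *The expected number of disagreeing points is $o(R^d)$.*

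*Proof.* Cancel the common edges of $\alpha$ and $\beta$, with multiplicity. At each disagreeing point, pair every remaining $\alpha$-edge with a remaining $\beta$-edge, and call each pair a *passage*. The passages link the edges into alternating trails. A closed trail has $S=0$, so almost surely there are none, by (3). The other trails end in $A$. The number $\nu$ of trails meeting $X$ is thus at most $2I_t$ for every $t$, and $\mathbb E\nu=o(R^d)$.

Fix $r$. Mark one passage at each disagreeing point whose $r$-box contains another point of $X$. Choose pairings, marks and orientations using only $N$ and the labelled graphs. Define $V$, $h$, $z$ and $Z_p^\pm$ as in Section 3, now with $D=2\sqrt d\,r$.

Take two marks on one trail and switch the segment between them, in either cover. Then join each of its two ends to another point of the same $r$-box. All degrees are now at least $2$, so (K1) gives $|S|\le D$. It follows that a mark with $k$ later marks on its trail has $|Z_p^+|\ge\frac12(1-(1-p)^k)$. Summing over marks and using $|Z_p^+|\le 1$ gives
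$$\#\{v\in V:|Z_p^+(v)|\ge1/4\}\ge\frac{|V|}4-\frac\nu{2p}.$$

Step 2 of Section 3 needs one change, because the trail may pass through $v$ a second time. Suppose it does, with $k$ marks strictly between the two passages. Call $p$ *exceptional for $v$* if $\eta<(1-p)^k<1-\eta$. Each mark has at most $C_\eta$ exceptional dyadic values. For any other $p$, either the marks between the passages or those beyond the second passage have total weight at most $\eta$ in (1).

Now fix $N$, the other points, and the $\alpha$- and $\beta$-neighbours of a regular mark $v$. There are at most $n_v^4$ choices of neighbours, and by (T) each choice fixes the trails and marks. Suppose $p$ is not exceptional. After discarding terms of total weight at most $\eta$ and removing a common factor of modulus one, we have
$$Z_p^-(v)=c_-,\qquad Z_p^+(v)=c_+e^{i\varphi(x)/D}.$$
Here $c_\pm$ do not depend on the position $x$ of $v$. The function $\varphi$ has the form (3) and comes from one or both passages.

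For $\eta\le1/8$, the conditions $|Z_p^+|\ge1/4$ and $|Z_p^+-Z_p^-|\le\eta$ therefore confine $e^{i\varphi(x)/D}$ to a fixed disc of radius $24\eta$. Using (4) and averaging over $J$ dyadic scales as before, we get
$$\tfrac14\mathbb E|V|\le2^J\mathbb E\nu+\mathbb EI_t+\omega(24\eta)R^d+C_\eta R^d/J.$$
Hence $\mathbb E|V|=o(R^d)$. The expected number of points alone in their $r$-box is at most $2e^{-r^d}R^d$. Let $r\to\infty$. ∎

For $x\in Q$, let
$$u(x)=\bigl[K(X+A+x)-K(X+A)\bigr]-\bigl[K(X+x)-K(X)\bigr].$$

**Lemma 10.** *Uniformly over exteriors that depend only on $|X|$,*
$$\mathbb E\int_Q\min(1,|u(x)|)\,dx=o(R^d).$$

*Proof.* The function $u$ is $2$-Lipschitz. By (K1), for almost every $x$ the gradient of each bracket is half the sum of the unit vectors pointing from the two neighbours of $x$ to $x$. So $\nabla u(x)=0$ unless $x$ disagrees in the configuration $X+x$. The Mecke formula and Lemma 9, applied with the exterior $A(|X|-1)$, give $\mathbb E\int_Q|\nabla u|=o(R^d)$.

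Suppose an $r$-box $q$ contains two points of $X$ within distance $\eta<1$. By (K2), $|u|\le4\eta$ on a subset of $q$ of volume at least $c\eta^d$. The $L^1$ Poincaré inequality then gives
$$\int_q(|u|-4\eta)_+\le C_{r,\eta}\int_q|\nabla u|.$$
The probability that $q$ contains no such pair tends to zero as $r\to\infty$. Sum over $q$, and let $R\to\infty$, then $r\to\infty$, then $\eta\to0$. ∎

*Proof of Proposition 8 for $K$.* Let $x$ be an independent uniform point of $[0,L)^d$. Let $Y'=LP_n$ in the Poisson case and $Y'=LU_{n-1}$ in the fixed-size case. Put $\Delta=G(Y'+x)-G(Y')$. The Poisson Poincaré inequality in the first case, and the Efron–Stein inequality in the second, give $\operatorname{Var}G\le n\,\mathbb E\Delta^2$.

Condition on the block $Q$ containing $x$, the points outside it, and the number of points inside it. Then $\Delta=u(x)$, and the inside points are independent and uniform. Bound the conditional mean of $\min(1,|u(x)|)$ by its supremum over exteriors, given the number of inside points. As $n\to\infty$, this number converges in total variation to a Poisson($R^d$) variable. Lemma 10 therefore gives
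$$\lim_{R\to\infty}\limsup_{n\to\infty}\mathbb E\min(1,|\Delta|)=0.$$

By (K2), $\mathbb P(|\Delta|>s)\le Ce^{-cs^d}$, uniformly in $R$ and $n$. (For a cube holding fewer than two points, the increment is at most its diameter.) So the same double limit holds for $\mathbb E\Delta^2$. Since $n\le2s_n^2$, the proposition follows. ∎

## 7. Proof of Theorems 1 and 2

Let $F$ be $M$ or $K$, in the stated dimensions.

### Block sums are asymptotically Gaussian

Fix $\lambda_0$ and $R$. Let $T(Y)=\sum_QF(Y\cap Q)$, a sum over $m=(L/R)^d$ blocks. Adding one point changes $T$ by at most $\sqrt d\,R$.

For Poisson input and any constant $b$, the variable $T(Y)-b|Y|$ is a sum of $m$ independent identically distributed terms. Their fourth moments are bounded, and their common variance converges because $\lambda\to\lambda_0$. After centring and dividing by $s_n$, the sum converges to a possibly degenerate normal law, and its variance converges too.

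For fixed sample size we use the usual de-Poissonization argument (compare [KL, PY]). Let $Y_k$ consist of the first $k$ points of an independent uniform sequence in $[0,L)^d$. Then
$$\mathbb E[T(Y_{k+1})-T(Y_k)\mid Y_k]=\frac1m\sum_Qa(Y_k\cap Q),$$
where $a$ is the mean cost of adding a uniform point to a block. The function $a$ is bounded.

Uniformly for $|k-n|\le n^{2/3}$, this average has variance $O(1/n)$, by the Efron–Stein inequality. In the same range its mean converges to a constant $b$, by Poisson approximation in one block. The remaining parts of the increments of $T(Y_k)$ are bounded martingale differences. Hence, for an independent Poisson($n$) variable $\xi$,
$$\|T(Y_\xi)-T(Y_n)-b(\xi-n)\|_2=o(\sqrt n).$$
The event $|\xi-n|>n^{2/3}$ contributes negligibly here, because the increments are bounded. Since $s_n$ has order $\sqrt n$, the variable $T(Y_n)$ inherits the Gaussian limit and the convergence of the variance from $T(Y_\xi)-b\xi$.

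### Removing the blocks

For either sample, put $\Xi_n=(F(Y)-\mathbb EF(Y))/s_n$. By scaling, this is the normalized variable in the theorems.

Let $\varepsilon>0$. By Proposition 8 and the preceding argument, there are centred variables $\Xi_n^\varepsilon$ and a number $\sigma_\varepsilon\ge0$ such that
$$\limsup_n\|\Xi_n-\Xi_n^\varepsilon\|_2\le\varepsilon,\qquad\|\Xi_n^\varepsilon\|_2\to\sigma_\varepsilon,\qquad\Xi_n^\varepsilon\Rightarrow\mathcal N(0,\sigma_\varepsilon^2).$$
Hence $\|\Xi_n\|_2$ converges to a finite limit, and $\sigma_\varepsilon$ tends to that limit as $\varepsilon\to0$. Comparing characteristic functions gives the central limit theorem.

This defines $\tau^2$ and $\sigma^2$. Since $\operatorname{Var}F(P_n)\ge\mathbb E\operatorname{Var}(F(P_n)\mid|P_n|)$, we have $\sigma^2\ge\tau^2$.

### The variance is positive

Suppose $\tau=0$. Fix $0<\varepsilon<1$ and divide $[0,1]^d$ into cubes of side $s=1/\lceil n^{1/d}/\varepsilon\rceil$. For $j\in\{2,3\}$, count the $j$-subsets of $U_n$ that lie in a single cube, and let $W_{n,j}$ be this count divided by its mean.

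The count has mean at least $c_\varepsilon n$. Its variance is at most $C_\varepsilon n$, because the indicators of two subsets are independent unless the subsets share at least two points. So $\operatorname{Var}W_{n,j}\le C_\varepsilon/n$. Since $\tau=0$, Cauchy–Schwarz gives
$$\mathbb E[F(U_n)\mid\text{the first }j\text{ points share a cube}]=\mathbb E[F(U_n)W_{n,j}]=\mathbb EF(U_n)+o(n^{-1/d}).$$

For $M$, take $j=2$ and delete the close pair. By (M1),
$$|\mathbb EM(U_n)-\mathbb EM(U_{n-2})|\le\sqrt d\,s+o(n^{-1/d}).$$
For $K$, compare $n$ points with $j=3$ to $n-1$ points with $j=2$, by deleting one point of the triple. By (K2),
$$|\mathbb EK(U_n)-\mathbb EK(U_{n-1})|\le\sqrt d\,s+o(n^{-1/d}).$$

Since $s\le\varepsilon n^{-1/d}$ and $\varepsilon$ is arbitrary, these increments are $o(n^{-1/d})$. Summing them gives $\mathbb EF(U_n)=o(n^{1-1/d})$.

For even $n$, however, both $M$ and $K$ are at least half the sum of the nearest-neighbour distances. That sum has mean at least $cn^{1-1/d}$. This contradiction shows that $\tau>0$, and completes the proof of both theorems. ∎

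## References

[AW] M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, *Comm. Math. Phys.* 130 (1990).

[C1] S. Chatterjee, A short survey of Stein's method, *Proc. ICM Seoul* (2014).

[C2] S. Chatterjee, A general method for lower bounds on fluctuations of random variables, *Ann. Probab.* 47 (2019).

[Ef] B. Efron, Increasing properties of Pólya frequency functions, *Ann. Math. Statist.* 36 (1965).

[Ep] D. Eppstein, Maximizing the sum of radii of disjoint balls or disks, arXiv:1607.02184.

[F] S. Feng, Variance bounds for minimum perfect matching problem by random walk on multinomial distribution, arXiv:2610.14337.

[JP] M. Jünger and W. Pulleyblank, New primal and dual matching heuristics, *Algorithmica* 13 (1995).

[KL] H. Kesten and S. Lee, The central limit theorem for weighted minimal spanning trees on random points, *Ann. Appl. Probab.* 6 (1996).

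[KR] K. Krishnan and G. Ray, Uniqueness and CLT for the ground state of the disordered monomer-dimer model on $\mathbb Z^d$, arXiv:2406.13089.

[LP] G. Last and M. D. Penrose, Percolation and limit theory for the Poisson lilypond model, arXiv:1008.0769.

[Mc] R. J. McCann, A convexity principle for interacting gases, *Adv. Math.* 128 (1997).

[NS] C. M. Newman and D. L. Stein, Are there incongruent ground states in 2D Edwards–Anderson spin glasses?, *Comm. Math. Phys.* 224 (2001).

[PY] M. D. Penrose and J. E. Yukich, Central limit theorems for some graphs in computational geometry, *Ann. Appl. Probab.* 11 (2001).

[R] W. T. Rhee, On the fluctuations of simple matching, *Oper. Res. Lett.* 16 (1994).

[S] Z.-Y. Su, A boundary comparison method for Gaussian fluctuations in planar Euclidean optimization, arXiv:2611.31241.

[T1] M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, *Publ. Math. IHÉS* 81 (1995).

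[T2] M. Talagrand, Transportation cost for Gaussian and other product measures, *Geom. Funct. Anal.* 6 (1996).

[Y] J. E. Yukich, *Probability Theory of Classical Euclidean Optimization Problems*, Lecture Notes in Math. 1675, Springer (1998).
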